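\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\epf}{\hfill$\square$\medskip}

\title{The construction of all algebraic solutions\\ of the Darboux--Egoroff system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{tabular}[h]{lcl}
2020 MSC &:& 53D45, 34M56, 37K10, 20F55\\
Keywords &:& Frobenius manifold, Darboux--Egoroff system, tau-function,\\
&& Stokes matrix, reflection group, quasi-Coxeter element
\end{tabular}

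\begin{abstract}
Semisimple Frobenius manifolds are governed by the homogeneous Darboux--Egoroff
system. We determine all its algebraic solutions, in every dimension. Apart from
elementary summands of size two, they come from tuples of roots of a finite
reflection group that satisfy a genus zero condition. They are given by a finite
determinant which generalizes the KP tau-function of van de Leur and Martini.
The solutions of these authors belong to the group $A_1^n$, and they exhaust the
indecomposable rational solutions for $n\ge3$. As an application we prove
Dubrovin's conjecture that irreducible semisimple algebraic Frobenius manifolds
with degrees in $(0,1]$ correspond to quasi-Coxeter conjugacy classes.
\end{abstract}

\section{Introduction}

\noindent
A Frobenius manifold is the geometric form of a quasi-homogeneous solution of the
WDVV equations. In the semisimple case Dubrovin \cite{Du1}, \cite{Du2} reduced
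these equations to the Darboux--Egoroff system for a symmetric $n\times n$ matrix
of rotation coefficients, homogeneous of degree $-1$. For $n=3$ this is a
Painlev\'e VI equation, so the general solution is highly transcendental. It is
natural to ask which solutions are algebraic.

Van de Leur and Martini \cite{LM} obtained a family of rational solutions for every
$n$ from polynomial tau-functions of the $n$-component KP hierarchy. A member of
this family depends on an isotropic basis of $\C^n$ and on integers $k_\alpha$.
Its isomonodromy tau-function is the power $-\frac12$ of the KP tau-function. The
construction was explained in terms of a twisted loop group and extended to
non-homogeneous solutions in \cite{L}, and it was applied to Painlev\'e VI in
\cite{AL}. For $n=3$ the algebraic solutions are known from the work of Dubrovin
and Mazzocco \cite{DM}, \cite{Ma1}, \cite{Ma2}.

For general $n$ a necessary condition is known. The Stokes matrix of an algebraic
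solution has a finite braid group orbit, and Stefanov \cite{St} showed that such
orbits come from finite reflection groups (see also Michel \cite{Mi}). Dubrovin
conjectured that irreducible semisimple algebraic Frobenius manifolds with positive
degrees correspond to quasi-Coxeter conjugacy classes; see \cite{Du2} and the
accounts in \cite{Di}, \cite{DLM}, \cite{Se}. The Coxeter classes give the
polynomial Frobenius manifolds \cite{Du1}, \cite{He}. Dinar \cite{Di} constructed
algebraic manifolds for the regular cuspidal classes of Weyl groups, and explicit
potentials for some classes can be found in \cite{Se}. As far as we know, neither a
construction for all classes nor a classification of the algebraic solutions for
$n>3$ has been given.

In this paper we give both. Let $v_1,\dots,v_n$ be roots that span a space of
dimension $r$ and whose reflections generate a finite group. Let $f$ be the
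dimension of the fixed space of the product of these reflections. We say that the
tuple has genus zero if $n=r+f$. To every such tuple we attach an algebraic
solution $\Gamma^0$. We then repeat the construction of \cite{LM} with $\Gamma^0$
in the place of the zero solution. The main result (Theorems \ref{t1} and \ref{t2})
is that this always gives an algebraic solution, and that it gives every algebraic
solution, up to direct summands of size two. In particular a finite braid orbit is
far from sufficient for algebraicity.

Several ingredients are taken from earlier work. The solution $\Gamma^0$ is an
equivariant version of the rotation coefficients of Hurwitz spaces in the form given
by Kokotov and Korotkin \cite{KK}. We find its Stokes matrix from Laplace integrals,
as Shramchenko \cite{Sh} did for those spaces. The passage from $\Gamma^0$ to the
other solutions is a Schlesinger transformation in the sense of Jimbo and Miwa
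\cite{JM}. The equation $n=r+f$ occurs in the combinatorics of reflection
factorizations, where it characterizes parabolic quasi-Coxeter elements \cite{DLM}.

The paper is organized as follows. In \S2 we recall the monodromy data of a
solution. In \S3 we show that an algebraic solution determines a tuple of genus
zero; this includes a short proof of the part of Stefanov's theorem that we need.
In \S4 we construct $\Gamma^0$. The main theorems are proved in \S5, together with
the formula for the tau-function and the classification of rational solutions. In
\S6 we pass to Frobenius manifolds and prove Dubrovin's conjecture. Examples are
given in \S7.

Our conventions for Frobenius manifolds are those of \cite{Du1} and \cite{LM}.

\section{The Darboux--Egoroff system and its monodromy data}

\noindent
Let $X=\{u\in\C^n\,|\,u_i\ne u_j\text{ for }i\ne j\}$ and
$\partial_l=\partial/\partial u_l$. By a {\it solution} we mean a symmetric matrix
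$\Gamma=(\gamma_{ij}(u))$ with zero diagonal such that
\begin{equation}
\label{DE}
\partial_l\gamma_{ij}=\gamma_{il}\gamma_{lj}\quad(i,j,l\text{ distinct}),\qquad
\sum_l\partial_l\gamma_{ij}=0,\qquad
\sum_lu_l\partial_l\gamma_{ij}=-\gamma_{ij}.
\end{equation}
It is {\it algebraic} or {\it rational} if its entries are such functions of $u$.
It is {\it decomposable} if it is block diagonal for some partition of the indices;
the blocks are then solutions in their own variables. The solutions of size two are
$\gamma_{12}=\ii\nu/(u_1-u_2)$ with $\nu\in\C$. We call $\nu$ the exponent of such a
solution.

Put $U=\mathrm{diag}(u_1,\dots,u_n)$, $E_l=\partial_lU$, $\V=[\Gamma,U]$ and
$\V_l=[\Gamma,E_l]$. The matrices $\V$ and $\V_l$ are skew-symmetric. The system
(\ref{DE}) is the compatibility condition of
\begin{equation}
\label{Lax}
z\partial_z\varphi=(zU+\V)\varphi,\qquad \partial_l\varphi=(zE_l+\V_l)\varphi .
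\end{equation}
The Frobenius structure is built from the solutions of
\begin{equation}
\label{psi}
\partial_l\psi=\V_l\psi,\qquad 1\le l\le n.
\end{equation}

Let $\Gamma$ be holomorphic near a point with
$\mathrm{Re}\,u_1<\dots<\mathrm{Re}\,u_n$. Let $H$ be the $n$-dimensional space of
solutions of (\ref{Lax}), where $z$ lies on the universal cover of $\C^\times$.
Define
\[
(Mx)(z)=x(e^{2\pi\ii}z),\qquad
\langle x,y\rangle=x(e^{\pi\ii}z)^\top y(z),\qquad x,y\in H.
\]
The form $\langle\ ,\ \rangle$ is constant and nondegenerate, and
$\langle y,x\rangle=\langle x,My\rangle$. Hence $M$ is an isometry, and it commutes
with all isometries. We write $H_\zeta$ for its generalized eigenspaces. The spaces
$H_\zeta$ and $H_{\zeta'}$ are orthogonal unless $\zeta\zeta'=1$. The symmetric form
\[
(x,y)=\langle x,y\rangle+\langle y,x\rangle
\qquad\text{has radical}\qquad K=\ker(1+M).
\]
We use three standard facts; see \cite[Lecture 4]{Du2} for the first two and
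\cite{Le} for the third.

(i) There is a unique basis $\Phi=(\varphi_1,\dots,\varphi_n)$ of $H$, the
{\it canonical basis}, such that
\begin{equation}
\label{as}
\Phi\sim(I+\Phi_1z^{-1}+\cdots)e^{zU},\qquad z\to\infty,\quad 0\le\arg z\le\pi .
\end{equation}
The off-diagonal part of $\Phi_1$ is $\Gamma$. The {\it Stokes matrix}
$S=(\langle\varphi_i,\varphi_j\rangle)$ is upper triangular with ones on the
diagonal.

(ii) Let $s_ix=x-(\varphi_i,x)\varphi_i$. The braid group $B_n$ acts (on the right)
on the bases with such a triangular matrix by
\[
\sigma_i:\ (\varphi_i,\varphi_{i+1})\mapsto(s_i\varphi_{i+1},\varphi_i),
\]
the other vectors being fixed. Continue $\Gamma$ and $H$ along a path that represents
$\beta\in B_n$, and renumber the $u_i$ by their real parts. Then the canonical basis
at the end of the path is the continuation of $\Phi\cdot\beta$.

(iii) For $a\in\mathbb R$ let $F^a$ be the space of $x\in H$ such that
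$x(z)=O(|z|^{a-\varepsilon})$ for all $\varepsilon>0$, as $z\to0$ in any sector.
This {\it Levelt filtration} is $M$-stable and does not depend on $u$. The
multiplicity of $\mu$ as an eigenvalue of $\V$ is the dimension of
$(F^a\cap H_\zeta)/(F^{>a}\cap H_\zeta)$, where $a=\mathrm{Re}\,\mu$ and
$\zeta=e^{2\pi\ii\mu}$.

Letting $z\to0$ shows that $\langle F^a,F^b\rangle=0$ for $a+b>0$. The spectrum of
$\V$ is symmetric, so by (iii)
\begin{equation}
\label{dual}
(F^a)^\perp=F^{>-a}.
\end{equation}

In the canonical basis $M=S^{-1}S^\top$, and therefore $M=-s_1\cdots s_n$ by
Coleman's formula (see \cite{Mi}). Applying $\sigma_{n-1},\dots,\sigma_1$ in turn
gives the basis $(M\varphi_n,\varphi_1,\dots,\varphi_{n-1})$. So the full twist acts
as $M$. The same holds for any {\it block}, by which we mean a set of consecutive
vectors in a basis of the orbit $\Phi\cdot B_n$. If a block has matrix $S'$, then its
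full twist acts on its span as $M'=S'^{-1}S'^\top$. In particular $\sigma_i^{2N}$
acts on the plane of $\varphi_i,\varphi_{i+1}$ as $M_i^N$, where
\begin{equation}
\label{Mi}
M_i=\begin{pmatrix}1-g^2&-g\\ g&1\end{pmatrix},\qquad
g=\langle\varphi_i,\varphi_{i+1}\rangle .
\end{equation}

\begin{lemma}
\label{l1}
Let $\Gamma$ and $\Gamma'$ have the same Stokes matrix, and identify their spaces $H$
by the canonical bases. Then $Q=\Phi\Phi'^{-1}$ is a polynomial in $z^{-1}$ with
constant term $I$. If also $F=F'$, then $\Gamma=\Gamma'$. Furthermore, if both $S$ and
$F$ split along a partition of the indices, then so does $\Gamma$.
\end{lemma}
\pf
The matrix $Q$ is single-valued in $z$ and has at most a pole at $0$. It satisfies
$Q(-z)^\top Q(z)=I$. It tends to $I$ at infinity in the closed upper half-plane, and
hence in all directions. This proves the first statement.

Suppose that $F=F'$. By (\ref{dual}) there are bases $x_\alpha\in F^{a_\alpha}$ and
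$y_\alpha\in F^{-a_\alpha}$ with $\langle y_\alpha,x_\beta\rangle=\delta_{\alpha\beta}$.
Let $y'_\alpha$ be the corresponding solutions for $\Gamma'$. Then
$Q=\sum_\alpha x_\alpha(z)y'_\alpha(e^{\pi\ii}z)^\top=O(|z|^{-\varepsilon})$, so $Q=I$.

For the last statement let $\epsilon$ be the diagonal matrix that equals $1$ on one
part and $-1$ on the other. The solution $\epsilon\Gamma\epsilon$ has the data
$\epsilon S\epsilon=S$ and $\epsilon F=F$, so it equals $\Gamma$.
\epf

For a basis $\varphi$ in the orbit, let $B(\varphi)$ be the group of braids $\beta$
such that $\varphi\cdot\beta=\rho(\beta)\varphi$ for an isometry $\rho(\beta)$ that
preserves $F$. Then $\rho$ is a representation of $B(\varphi)$.

\begin{lemma}
\label{l2}
(a) If $\Gamma$ is algebraic, then $B(\varphi)$ has finite index in $B_n$. If $\Gamma$
is rational, then $B(\varphi)$ contains all pure braids.

(b) If $\sigma_i^{2N}\in B(\varphi)$ and $M_i^N-1$ is invertible, then $\Gamma$ has a
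direct summand of size two whose exponent $\nu$ makes $e^{\pm2\pi\ii\nu}$ the
eigenvalues of $M_i$.
\end{lemma}
\pf
(a) The groups $B(\varphi)$ are conjugate, so we may take $\varphi=\Phi$. All branches
of $\Gamma$ are holomorphic on a Zariski open set $X^\circ\subset X$, and
$\pi_1(X^\circ)$ maps onto the pure braid group. The loops that fix the given branch
form a subgroup of finite index, which is the whole group in the rational case.
Continuation along such a loop is an isometry of $H$ that preserves $F$. Now apply
(ii).

(b) The map $\rho(\sigma_i^{2N})$ is $M_i^N$ on the plane of $\varphi_i,\varphi_{i+1}$
and fixes the other basis vectors. It is an isometry, so the image of $M_i^N-1$, which
is the whole plane, is orthogonal on both sides to the other basis vectors. The
projection onto the plane is a polynomial in $\rho(\sigma_i^{2N})$, so it preserves
$F$. Apply Lemma \ref{l1} to the continuation of $\Gamma$ whose canonical basis is
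$\varphi$.
\epf

\section{Algebraic solutions and finite reflection groups}

\noindent
A {\it root tuple} is a sequence of vectors $v_1,\dots,v_n$ with $(v_i,v_i)=2$ that
span a real Euclidean space, such that their reflections $s_i$ generate a finite
group $W$. We write $\h$ for the complexification of this space, and put
\[
c=s_1\cdots s_n,\qquad r=\dim\h,\qquad f=\dim\h^c .
\]
The tuple has {\it genus zero} if $n=r+f$.

In this section $\Gamma$ is an algebraic solution which has no summand of size two
with irrational exponent. Let $v_i$ be the image of $\varphi_i$ in $\h=H/K$.

The first proposition is a consequence of Stefanov's theorem \cite{St}, and we give a
different proof. Its second step is modelled on Vafa's proof \cite{Va} that conformal
dimensions are rational. Its third step is Michel's argument \cite{Mi}, which uses an
idea of Vinberg recorded in \cite{DM}.

\begin{proposition}
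\label{p1}
The vectors $v_1,\dots,v_n$ form a root tuple.
\end{proposition}
\pf
{\it Step 1.} By Lemma \ref{l2} and the assumption on $\Gamma$, the eigenvalues of
$M_i$ are roots of unity, for every $i$ and every basis in the orbit. Since
$\mathrm{tr}\,M_i=2-g^2$, this gives $g=2\sin\pi q$ with $q\in\mathbb Q$. The braid
$\sigma_i$ moves $\varphi_i$ one place to the right without changing it. So every
subsequence of the canonical basis occurs as a block. It follows that all entries of
$S$ are totally real algebraic integers.

{\it Step 2.} Consider a block of $m\ge2$ vectors in a basis $\varphi$, with span $H'$
and operator $M'$. We claim that every eigenvalue $\zeta$ of $M'$ is a root of unity.
Let $B_m\subset B_n$ be the braid group of the block. The subgroup
$B'=B_m\cap B(\varphi)$ has finite index $p$ in $B_m$, and it acts on $H'$ commuting
with $M'$. Let $\chi$ be the determinant of this action on the generalized eigenspace
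of $\zeta$, and let $e$ be the dimension of that space.

Induce $\chi$ to a $p$-dimensional representation of $B_m$, and put $N=2\cdot p!$. The
$N$-th power of a generator $\sigma_i$ of $B_m$ acts by a diagonal matrix with entries
$\chi(\beta\sigma_i^N\beta^{-1})$. These are roots of unity by Step 1, applied to the
bases $\varphi\cdot\beta$. Hence the generators have determinants of finite order, and
so do all elements of $B_m$. The $N$-th power of the full twist acts as the scalar
$\zeta^{eN}$. Thus $\zeta^{eNp}$ is a root of unity.

{\it Step 3.} Let $S'$ be a principal submatrix of $S$. Then
$\det(S'+S'^\top)=\det(1+M')$. This is non-negative, because $M'$ is real and its
eigenvalues have modulus one. So $G=S+S^\top$ is positive semidefinite. The same
argument applies to all Galois conjugates of $G$.

For $w\in W$ the numbers $(wv_i,v_j)$ are integer polynomials in the entries of $G$.
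They are therefore algebraic integers in a fixed number field. By the Cauchy--Schwarz
inequality all their conjugates lie in $[-2,2]$. Only finitely many such numbers exist,
and they determine $w$. So $W$ is finite.
\epf

For the next proposition we need a result of Lewis and Reiner
\cite[Corollary 1.4]{LR}. Suppose that a product of $m$ reflections in a finite real
reflection group is also a product of fewer than $m$ reflections. Then the tuple can be
changed by the moves $(s,s')\mapsto(ss's,s)$ and their inverses into a tuple whose first
two entries are equal. By Carter's lemma \cite{Ca} the hypothesis holds whenever the $m$
roots are linearly dependent.

\begin{proposition}
\label{p2}
The tuple $v_1,\dots,v_n$ has genus zero, and $F^{1/2}\cap H_{-1}=K$.
\end{proposition}
\pf
On $\h$ the operator $M=-c$ has finite order. So $H_{-1}/K=\h^c$ and
$\dim H_{-1}=n-r+f$. The operator $1+M$ maps $H_{-1}$ into $K$ with kernel $K$. Hence
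$f\le n-r$.

Put $\Lambda=F^{1/2}\cap H_{-1}$. The jumps of $F$ on $H_{-1}$ lie in
$\frac12+\mathbb Z$. So by (\ref{dual}) the space $\Lambda$ is its own orthogonal
complement in $H_{-1}$, and $\dim\Lambda=\frac12(n-r+f)$. It is enough to show that
$K\subset\Lambda$. Indeed this gives $n-r\le f$, so that $n-r=f$ and $K=\Lambda$.

Suppose that in some basis $\varphi$ of the orbit the images of $\varphi_i$ and
$\varphi_{i+1}$ in $\h$ agree up to a sign $\epsilon$. We then call
$\delta=\varphi_i-\epsilon\varphi_{i+1}\in K$ a {\it vanishing cycle}. Here
$g=2\epsilon$, $\langle\varphi_i,\delta\rangle=-1$ and
$\langle\varphi_{i+1},\delta\rangle=-\epsilon$. For the other basis vectors
$\langle\varphi_l,\delta\rangle=0$, by triangularity and because $\delta\in K$. Choose
an even $N>0$ with $\sigma_i^{2N}\in B(\varphi)$. From (\ref{Mi}) we get
\[
\rho(\sigma_i^{2N})x=x-2N\langle x,\delta\rangle\delta,\qquad x\in H.
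\]
This map preserves $\Lambda$. So for $x\in\Lambda$ we have
$\langle x,\delta\rangle\delta\in\Lambda$, and pairing with $x$ gives
$\langle x,\delta\rangle^2=0$. Hence $\delta\in\Lambda^\perp=\Lambda$.

It remains to show that the vanishing cycles span $K$. We prove, by induction on the
size of a block with span $H'$, that $H'\cap K$ is spanned by vanishing cycles. If
$H'\cap K\ne0$, then the roots of the block are linearly dependent. By the result of
Lewis and Reiner we may braid the block so that its first two vectors give a vanishing
cycle $\delta$. Let $H''$ be the span of the new block without its first vector. Then
$H'\cap K=\C\delta\oplus(H''\cap K)$, and the induction hypothesis applies to $H''$.
\epf

\section{The solution attached to a tuple of genus zero}

\noindent
Now start from a root tuple of genus zero, and let $u$ be close to a real point with
$u_1<\dots<u_n$. Let $C\to\mathbb P^1$ be the Galois cover with group $W$, unbranched
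outside $u_1,\dots,u_n,\infty$, whose monodromy around $u_j$ is $s_j$. The loops are
simple loops that start in the upper half-plane. We describe a $W$-equivariant
meromorphic function $h:C\to\h$ by its branch $h(\lambda)$ on the upper half-plane.
Continuation around $u_j$ replaces this branch by $s_jh$. In the local coordinate
$x_j=\sqrt{2(\lambda-u_j)}$ the function $(h,v_j)$ is odd, and the component of $h$
orthogonal to $v_j$ is even.

Triangulate $\mathbb P^1$ with the branch points among the vertices, and consider the
equivariant $\h$-valued cochains on $C$. Each cell contributes dimension $r$, except
that $u_j$ contributes $r-1$ and $\infty$ contributes $f$. Since $\h^W=0$, the Euler
characteristic gives
\begin{equation}
\label{H1}
\dim\,(H^1(C,\C)\otimes\h)^W=n-r-f=0 .
\end{equation}
So there is no nonzero equivariant holomorphic differential. Moreover
$(H^1(C,\mathcal O)\otimes\h)^W=0$, so every equivariant system of principal parts
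belongs to an equivariant function. That function is unique because $\h^W=0$.

Let $h_i$ be the equivariant function whose only poles are simple poles above $u_i$,
with principal part $v_i/(2x_i)$. Define $\Gamma^0=(\gamma^0_{ij})$, with zero diagonal,
by
\begin{equation}
\label{seed}
(h_i,v_i)=x_i^{-1}+O(x_i),\qquad
(h_i,v_j)=-\gamma^0_{ij}\,x_j+O(x_j^3)\quad(j\ne i).
\end{equation}
The tuple of reflections has a finite braid orbit. By Riemann's existence theorem the
curves $C$ therefore form an algebraic family over a finite cover of $X$ (see
\cite{FV}). Since $h_i$ is the unique solution of a linear problem in this family, it is
algebraic in $(u,\lambda)$. Its expansion coefficients at the $u_j$ and at $\infty$ are
algebraic in $u$.

For $i\ne j$ the differential $(h_i,dh_j)$ has poles only above $u_j$ and $u_i$. Its
residues there are $\frac12\gamma^0_{ij}$ and $-\frac12\gamma^0_{ji}$, and both fibres
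have $|W|/2$ points. So $\Gamma^0$ is symmetric.

Next we differentiate at fixed $\lambda$. For $l\ne i$ the function $\partial_lh_i$ is
equivariant and has poles only above $u_l$. Since $\partial_lx_l=-1/x_l$, its principal
part is that of $\gamma^0_{il}h_l$. Uniqueness now gives the first of the following
equations. Applied to translations and dilations of $(u,\lambda)$, it gives the other
two:
\begin{equation}
\label{h}
\partial_lh_i=\gamma^0_{il}h_l\ \ (l\ne i),\qquad
\Big(\partial_\lambda+\sum_l\partial_l\Big)h_i=0,\qquad
\Big(\lambda\partial_\lambda+\sum_lu_l\partial_l\Big)h_i=-\tfrac12h_i .
\end{equation}
Let $h$ be the column $(h_1,\dots,h_n)^\top$, and put
\begin{equation}
\label{Lap}
\varphi_j(z)=\kappa\,z^{1/2}\int_{u_j}^{u_j+\ii\infty}e^{z\lambda}\,(h,v_j)\,d\lambda,
\qquad 0<\arg z<\pi .
\end{equation}
We may rotate the ray inside the upper half-plane. Watson's lemma then shows that, for a
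suitable constant $\kappa$, we have $e^{-zu_j}\varphi_j\to e_j$ as $z\to\infty$ in
$0\le\arg z\le\pi$. Here $e_j$ is the $j$-th unit vector.

The first equation of (\ref{h}) passes to the components of $\varphi_j$. There is no
boundary term, because $(h_i,v_j)$ vanishes at $u_j$ for $i\ne j$. The other two
equations give $\sum_l\partial_l\varphi_j=z\varphi_j$ and
$\sum_lu_l\partial_l\varphi_j=z\partial_z\varphi_j$. Together these are the equations
(\ref{Lax}) for $\Gamma^0$. Hence $\Gamma^0$ is a solution, and (\ref{Lap}) is its
canonical basis.

To find the Stokes matrix we take $u$ real. Let $h^{[p]}$ be the continuation of $h$ to
the lower half-plane through the interval $(u_p,u_{p+1})$, where $u_{n+1}=+\infty$. Then
$h^{[p-1]}=s_ph^{[p]}$. So on $(u_l,u_{l+1})$, for $l\ge j$, we have
\[
(h,v_j)=(h^{[l]},v_j)=(h^{[j]},v_j)+\sum_{j<p\le l}(v_j,v_p)(h^{[p]},v_p).
\]
Define $\varphi_p^-$ as in (\ref{Lap}), but with the integrand $(h^{[p]},v_p)$ and a ray
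from $u_p$ in the lower half-plane. For $\arg z=\pi$ all rays can be turned to the
positive real direction, and the last formula gives
\[
\varphi_j=\varphi_j^-+\sum_{p>j}(v_j,v_p)\varphi_p^- .
\]
We have $e^{-zu_p}\varphi_p^-\to e_p$ for $\pi\le\arg z\le2\pi$. Therefore
\[
\langle\varphi_p^-,\varphi_l\rangle=(\delta_{pl}+o(1))\,e^{z(u_l-u_p)}
\qquad\text{for }0\le\arg z\le\pi .
\]
Letting $z$ tend to $+\infty$ or $-\infty$ shows that this constant is $\delta_{pl}$.
Thus $S_{jl}=(v_j,v_l)$ for $j<l$.

Finally we solve (\ref{psi}). Let $\V^0$ and $\V_l^0$ be the matrices belonging to
$\Gamma^0$. The equations (\ref{h}) can be written as
\[
\partial_lh=\V^0_lh-E_l\partial_\lambda h,\qquad
(U-\lambda)\partial_\lambda h=(\V^0+\tfrac12)h .
\]
Insert the Puiseux expansion $h=\sum_{a\ge0}h^{(a)}\lambda^{-a}$ at infinity. For
$0\le a\le1$ we obtain
\[
\partial_lh^{(a)}=\V_l^0h^{(a)},\qquad \V^0h^{(a)}=(a-\tfrac12)h^{(a)} .
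\]
The entries of $h^{(a)}$ lie in an eigenspace of the monodromy at infinity. Its
dimension is the multiplicity of $e^{2\pi\ii a}$ in $c$. Taking coordinates in these
eigenspaces, for $0\le a\le 1$, we get $r+f=n$ algebraic solutions of (\ref{psi}).

These solutions are linearly independent. Indeed, suppose that a row vector $\xi$
annihilates all of them at some $u$. Then $\sum_i\xi_ih_i\,d\lambda$ is an equivariant
differential that is holomorphic everywhere, also above $\infty$. It vanishes by
(\ref{H1}), and so $\xi=0$. We have proved the following.

\begin{proposition}
\label{p3}
For a root tuple of genus zero, (\ref{seed}) defines an algebraic solution $\Gamma^0$
with Stokes matrix $S_{ij}=(v_i,v_j)$, $i<j$. The system (\ref{psi}) has a basis of
algebraic solutions that are eigenvectors of $\V^0$. The eigenvalues are $\frac12$ and
$-\frac12$, each with multiplicity $f$, and the numbers $a-\frac12$, where $0<a<1$ and
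$e^{2\pi\ii a}$ runs over the eigenvalues of $c$ different from $1$.
\end{proposition}

\section{Algebraic solutions of the Darboux--Egoroff system}

\noindent
We keep the tuple of \S4. The product $\psi^\top\psi'$ of two solutions of (\ref{psi})
is constant. Eigenvectors of $\V^0$ are orthogonal unless their eigenvalues have sum
zero. So we can choose an algebraic fundamental matrix
$\Psi^0=(\psi^0_1,\dots,\psi^0_n)$ of (\ref{psi}) with
\begin{equation}
\label{frame}
\V^0\Psi^0=\Psi^0\mu^0,\qquad \mu^0=\mathrm{diag}(\mu^0_\alpha),\qquad
\Psi^{0\top}\Psi^0=\eta:=(\delta_{\alpha+\beta,n+1}).
\end{equation}
Then $\mu^0_{n+1-\alpha}=-\mu^0_\alpha$. We call a position $(\alpha,\beta)$ a
{\it corner} if $\mu^0_\alpha=\frac12$ and $\mu^0_\beta=-\frac12$. A {\it corner matrix}
is one that vanishes in all other positions. The product of two corner matrices is zero,
and $z^{\mu^0}Rz^{-\mu^0}=zR$ for a corner matrix $R$.

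\begin{lemma}
\label{l3}
There are a unique series $A=\sum_{j\ge0}A_jz^j$ with $A_0=\Psi^0$ and a unique corner
matrix $R$, such that $(\Psi^0)^{-1}A_1$ vanishes in the corners and
\begin{equation}
\label{Az}
z\partial_zA=(zU+\V^0)A-A(\mu^0+zR).
\end{equation}
The $A_j$ are algebraic in $u$. Moreover there are corner matrices $R_l(u)$ such that
\begin{equation}
\label{Au}
\partial_lA=(zE_l+\V^0_l)A-zAR_l,\qquad A(-z)^\top A(z)=\eta .
\end{equation}
\end{lemma}
\pf
Write $A_j=\Psi^0\theta_j$. Then (\ref{Az}) reads
\[
(j-\mu^0_\alpha+\mu^0_\beta)(\theta_j)_{\alpha\beta}
=\big((\Psi^0)^{-1}U\Psi^0\theta_{j-1}-\theta_{j-1}R\big)_{\alpha\beta},\qquad j\ge1 .
\]
The factor on the left vanishes only for $j=1$ in the corners, and there the equation
determines $R$. This gives existence, uniqueness and algebraicity. The series converges
because $z=0$ is a regular singular point. The matrix
\begin{equation}
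\label{Y}
Y=Az^{\mu^0}(I+R\log z)
\end{equation}
is a fundamental solution of the first equation of (\ref{Lax}).

By compatibility $\partial_lY-(zE_l+\V^0_l)Y=-YR_l$ for some matrix $R_l$ independent of
$z$. Put $J=\partial_lA-(zE_l+\V_l^0)A$, which is $O(z)$. Then
\[
z^{-\mu^0}A^{-1}Jz^{\mu^0}(I+R\log z)+\partial_lR\,\log z=-(I+R\log z)R_l .
\]
As $z\to0$, the matrix $z^{-\mu^0}A^{-1}Jz^{\mu^0}$ equals a corner matrix plus
$O(|z|^\varepsilon)$ for some $\varepsilon>0$. It follows that $R_l$ is a corner matrix
and that $\partial_lR=0$. Then $J=-zAR_l$.

Put $Z(z)=A(-z)^\top A(z)$. The matrix $Y(e^{\pi\ii}z)^\top Y(z)$ does not depend on
$z$. Its terms without logarithms show that $z^{\mu^0}Zz^{\mu^0}$ does not depend on $z$
either. So $Z=\eta+zZ_1$, where $Z_1$ can be nonzero only in positions with
$\mu^0_\alpha=\mu^0_\beta=-\frac12$. In these positions
$Z_1=\eta\theta_1-\theta_1^\top\eta$ vanishes, because $\theta_1$ vanishes in the
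corners.
\epf

Now choose integers $k_1,\dots,k_n$ such that
\begin{equation}
\label{k}
k_{n+1-\alpha}=-k_\alpha,\qquad k_\alpha\ge0\ \text{ whenever }\ \mu^0_\alpha=\tfrac12 .
\end{equation}
Put $k=\mathrm{diag}(k_\alpha)$. Let $\W$ be the space of rows $w=(w_\alpha)$ with
$w_\alpha\in z^{k_\alpha}\C[[z]]$. It plays the role of the point of Sato's Grassmannian
in \cite{LM}. By (\ref{k}) it has two properties:
\begin{equation}
\label{W}
z\,\W R'\subset\W\ \text{ for every corner matrix }R',\qquad
w(z)\,\eta\,w'(-z)^\top\in\C[[z]]\ \text{ for }w,w'\in\W .
\end{equation}
Fix an integer $m\ge\max(1,|k_1|,\dots,|k_n|)$, and consider the linear map
\[
L:\ \xi=\xi_1z^{-1}+\dots+\xi_mz^{-m}\ \longmapsto\ \xi A\ \in\ z^{-m}\C[[z]]^n/\W ,
\]
where the $\xi_q$ are row vectors. Both spaces have dimension $mn$. In monomial bases the
determinant of $L$ is
\begin{equation}
\label{Delta}
\Delta(u)=\det\big((A_{p+q})_{i\alpha}\big),
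\end{equation}
where $A_j=0$ for $j<0$. The rows are indexed by $(i,q)$ with $1\le q\le m$, and the
columns by $(\alpha,p)$ with $-m\le p<k_\alpha$. Where $\Delta\ne0$, there is a unique
matrix
\begin{equation}
\label{T}
T=I+T_1z^{-1}+\dots+T_mz^{-m}\quad\text{such that}\quad D:=TAz^{-k}
\quad\text{is a power series in }z .
\end{equation}
The $T_q$ are given by Cramer's rule, so they are algebraic.

As in \cite{LM}, the isomonodromy tau-function of a solution is defined up to a constant
factor by $\partial_l\log\tau_I=\frac12\sum_j\gamma_{lj}^2(u_l-u_j)$.

\begin{theorem}
\label{t1}
For every root tuple of genus zero, every $\Psi^0$ as in (\ref{frame}) and all integers
as in (\ref{k}), the determinant $\Delta$ is not identically zero. The functions
\begin{equation}
\label{main}
\gamma_{ij}=\gamma^0_{ij}+(T_1)_{ij},\qquad i\ne j,
\end{equation}
form an algebraic solution $\Gamma$ of (\ref{DE}) with the same Stokes matrix as
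$\Gamma^0$. The matrix $\Psi=D|_{z=0}$ is an algebraic fundamental matrix of (\ref{psi})
for $\Gamma$, and $\V\Psi=\Psi(\mu^0+k)$. The isomonodromy tau-functions of $\Gamma$ and
$\Gamma^0$ are related by
\begin{equation}
\label{tau}
\tau_I=\tau_I^0\,\Delta^{-1/2}.
\end{equation}
\end{theorem}
\pf
By (\ref{Au}) we have $A(z)\eta A(-z)^\top=I$. So (\ref{W}) implies, for rows $\xi,\xi'$
of Laurent polynomials,
\begin{equation}
\label{pair}
\xi A\in\W\ \text{ and }\ \xi'A\in\W\quad\Longrightarrow\quad
\xi'(z)\,\xi(-z)^\top\in\C[[z]].
\end{equation}

{\it Step 1: $\Delta\not\equiv0$.} Suppose that $\Delta\equiv0$. On a small open set $L$
then has a nonzero kernel vector $\xi$ that depends holomorphically on $u$. Let
$bz^{-p}$ be its term of highest degree, so that $p\ge1$ and
$b=(b_1,\dots,b_n)\not\equiv0$. Put $\xi'=\partial_l\xi+\xi(zE_l+\V^0_l)$. By (\ref{Au})
and (\ref{W}),
\[
\xi'A=\partial_l(\xi A)+z\,\xi AR_l\in\W .
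\]
The coefficient of $z^{1-2p}$ in $\xi'(z)\xi(-z)^\top$ is $(-1)^pb_l^2$. Since $1-2p<0$,
(\ref{pair}) gives $b_l=0$. This holds for all $l$, which is a contradiction.

{\it Step 2: the symmetry of $T$.} By (\ref{pair}), $T(z)T(-z)^\top$ is a power series.
It is also a polynomial in $z^{-1}$ with constant term $I$, so it equals $I$. Hence $T_1$
is symmetric, $T^{-1}$ is a polynomial in $z^{-1}$, and $\det T=1$. Then
$\det D=\det A$, so $\Psi$ is invertible.

{\it Step 3: the linear system.} Define the Laurent polynomials
\[
\mathcal A=\big(z\partial_zT+T(zU+\V^0)\big)T^{-1},\qquad
\mathcal A_l=\big(\partial_lT+T(zE_l+\V_l^0)\big)T^{-1}.
\]
Expansion at infinity gives $\mathcal A=zU+\V+O(z^{-1})$ and
$\mathcal A_l=zE_l+\V_l+O(z^{-1})$, where $\V$ and $\V_l$ belong to (\ref{main}). On the
other hand (\ref{Az}) and (\ref{Au}) give
\[
\mathcal AD=z\partial_zD+D\big(\mu^0+k+z\,z^kRz^{-k}\big),\qquad
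\mathcal A_lD=\partial_lD+D\,z\,z^kR_lz^{-k}.
\]
By (\ref{k}) the matrices $z^kRz^{-k}$ and $z^kR_lz^{-k}$ are polynomials. So
$\mathcal A$ and $\mathcal A_l$ have no pole at $0$, and the terms $O(z^{-1})$ vanish.

Let $\Phi^0$ be the canonical basis of $\Gamma^0$. Then $\Phi=T\Phi^0$ solves
(\ref{Lax}), and therefore $\Gamma$ solves (\ref{DE}). This $\Phi$ is the canonical basis
of $\Gamma$, and by Step 2 the Stokes matrix is unchanged. Setting $z=0$ in the last
display gives the statements on $\Psi$.

{\it Step 4: the tau-function.} Insert (\ref{as}) in the first equation of (\ref{Lax}).
The diagonal terms of order $z^{-1}$ give $(\Phi_1)_{ll}=2\partial_l\log\tau_I$. Since
$\Phi_1=\Phi^0_1+T_1$, it remains to show that $\partial_l\log\Delta=-(T_1)_{ll}$.

We have $\partial_l\log\Delta=\mathrm{tr}(L^{-1}\partial_lL)$, and
\[
(\partial_lL)\xi=\xi_1E_lA+\big(\xi(zE_l+\V_l^0)-\xi_1E_l\big)A-z(\xi A)R_l
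\pmod{\W}.
\]
The third term is $L\xi$ followed by a nilpotent operator, so it does not contribute to
the trace. The second term contributes $m\,\mathrm{tr}\,\V^0_l=0$. The rows of $TA$ lie
in $\W$, so the first term equals $-L(\xi_1E_l(T-I))$. It contributes
$-\mathrm{tr}(E_lT_1)$.
\epf

We now show that there are no other algebraic solutions.

\begin{theorem}
\label{t2}
Let $\Gamma$ be a solution of (\ref{DE}) that has no direct summand of size two with
irrational exponent. The following are equivalent.

(a) $\Gamma$ is algebraic.

(b) The system (\ref{psi}) has an algebraic fundamental matrix.

(c) $\Gamma$ is a branch of one of the solutions (\ref{main}).
\end{theorem}
\pf
Theorem \ref{t1} shows that (c) implies (b). The equations
$\partial_l\psi_i=\gamma_{il}\psi_l$ for the components of $\psi$, $i\ne l$, show that
(b) implies (a).

Assume (a), and take a branch near a real point with $u_1<\dots<u_n$. By Propositions
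\ref{p1} and \ref{p2} it determines a root tuple of genus zero. By Proposition \ref{p3}
the solution $\Gamma^0$ of this tuple has the same Stokes matrix as $\Gamma$. We identify
the two spaces $H$. For $x\in H$ we write $x(z)$ and $x^0(z)$ for the solutions that
belong to $\Gamma$ and to $\Gamma^0$. By Lemma \ref{l1}, $x=Qx^0$, where $Q$ is a
polynomial in $z^{-1}$ with constant term $I$. We must choose $\Psi^0$ and $k$ so that
$Q=T$.

Put
\[
P_\nu=H_{e^{2\pi\ii\nu}}\quad(|\nu|<\tfrac12),\qquad P_{1/2}=K,\qquad
P_{-1/2}=H_{-1}/K .
\]
At fixed $u$, the space $H_\zeta$ is spanned by the columns of (\ref{Y}) with
$e^{2\pi\ii\mu^0_\alpha}=\zeta$. The columns with $\mu^0_\alpha=\frac12$ lie in $K$, and
they span it because $\dim K=n-r=f$. So the map $x\mapsto\lim_{z\to0}z^{-\nu}x^0(z)$
identifies $P_\nu$ with the space of solutions of (\ref{psi}) for $\Gamma^0$ that have
eigenvalue $\nu$. Under this map the pairing $\langle\ ,\ \rangle$ between $P_\nu$ and
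$P_{-\nu}$ becomes $e^{\pi\ii\nu}\psi^\top\psi'$.

The Levelt filtration $F$ of $\Gamma$ induces a filtration on each $P_\nu$, with jumps in
$\nu+\mathbb Z$. By Proposition \ref{p2} the jumps on $P_{1/2}$ are at least $\frac12$,
and those on $P_{-1/2}$ are at most $-\frac12$. By (\ref{dual}) the filtrations on
$P_\nu$ and $P_{-\nu}$ are dual. For $\nu>0$ choose a basis of $P_\nu$ adapted to the
filtration, and take the dual basis of $P_{-\nu}$. In $P_0$ choose a Witt basis adapted
to the isotropic flag. This gives a matrix $\Psi^0$ satisfying (\ref{frame}) and integers
satisfying (\ref{k}), such that $\psi^0_\alpha$ is the leading coefficient of an element
$y_\alpha\in F^{\mu^0_\alpha+k_\alpha}$.

Form $A$ and $Y$ with this $\Psi^0$, and fix $u$. If $\mu^0_\alpha\ne-\frac12$, the
$\alpha$-th column of $Az^{\mu^0}$ is $y_\alpha^0$. If $\mu^0_\alpha=-\frac12$, it is
$y^0_\alpha+x^0+x'^0\log z$ with $x,x'\in K$. In the second case
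$\mu^0_\alpha+k_\alpha\le-\frac12$, while $K\subset F^{1/2}$. So in both cases the
$\alpha$-th column of $QAz^{\mu^0}$ is $O(|z|^{\mu^0_\alpha+k_\alpha-\varepsilon})$.

Hence $QAz^{-k}$ is a power series. In particular $Q$ has a pole of order at most $m$. By
uniqueness in (\ref{T}) we have $Q=T$, and (\ref{main}) follows from (\ref{as}).
\epf

The columns of $TY=Dz^{\mu^0+k}(I+R\log z)$ have the leading terms
$\psi_\alpha z^{\mu^0_\alpha+k_\alpha}$, where $\psi_\alpha$ is the $\alpha$-th column of
$\Psi$. So the Levelt filtration of (\ref{main}) is the one given by the weights
$\mu^0_\alpha+k_\alpha$. By Lemma \ref{l1}, two choices of $(\Psi^0,k)$ give the same
solution exactly when they define the same filtrations on the $P_\nu$. For a fixed tuple
and a fixed list of pairs $(\mu^0_\alpha,k_\alpha)$, the solutions therefore form a flag
variety of the group $O(P_0)\times\prod_{\nu>0}GL(P_\nu)$.

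Consider the tuple of $n$ mutually orthogonal roots, for which $W=A_1^n$ and $S=I$. Here
$h_i=v_i/(2x_i)$, $\Gamma^0=0$, $\mu^0=0$ and $A=e^{zU}\Psi^0$. The columns $a_\alpha$ of
$\Psi^0$ are constant, and (\ref{T}) says that
$Te^{zU}a_\alpha=O(z^{k_\alpha})$. These are the conditions satisfied by the wave
function in \cite[\S6]{LM}. So we recover the solutions of van de Leur and Martini, and
(\ref{tau}) reduces to their formula for $\tau_I$.

\begin{corollary}
\label{c1}
Every indecomposable rational solution of (\ref{DE}) with $n\ge3$ is one of the solutions
of \cite{LM}.
\end{corollary}
\pf
Suppose that $S\ne I$. As in Step 1 of Proposition \ref{p1}, some basis in the orbit has
an adjacent pair with $g\ne0$. Then $\det(M_i-1)=g^2\ne0$. By Lemma \ref{l2} with $N=1$
the solution has a summand of size two, which is a contradiction. So $S=I$, and Theorem
\ref{t2} applies with the tuple of orthogonal roots.
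\epf

\section{Algebraic Frobenius manifolds}

\noindent
Let $\Gamma$ be a solution. Let $\psi_1,\dots,\psi_n$ be a basis of solutions of
(\ref{psi}) with $\V\psi_\alpha=\mu_\alpha\psi_\alpha$, and suppose that no component
$\psi_{i1}$ of $\psi_1$ vanishes identically. For indecomposable $\Gamma$ this last
condition is automatic, since $\partial_l\psi_{i1}=\gamma_{il}\psi_{l1}$ for $l\ne i$.
The formulas
\begin{equation}
\label{Frob}
\eta_{\alpha\beta}=\psi_\alpha^\top\psi_\beta,\qquad
\partial_it_\alpha=\psi_{i1}\psi_{i\alpha},\qquad
\frac{\partial^3\mathcal F}{\partial t^\alpha\partial t^\beta\partial t^\gamma}
=\sum_i\frac{\psi_{i\alpha}\psi_{i\beta}\psi_{i\gamma}}{\psi_{i1}},
\end{equation}
with $t_\alpha=\sum_\beta\eta_{\alpha\beta}t^\beta$, define a semisimple Frobenius
manifold. Its Euler field is $E=\sum_iu_i\partial_i$, its degrees are
$d_\alpha=1+\mu_1-\mu_\alpha$, and its charge is $d=-2\mu_1$. Every semisimple Frobenius
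manifold with diagonalizable $\nabla E$ is locally of this form \cite[Lecture 3]{Du1}.

The manifold is {\it algebraic} if the potential $\mathcal F$ can be taken to be an
algebraic function of the flat coordinates. It is {\it irreducible} if it is not locally
a product, that is, if $\Gamma$ is indecomposable.

\begin{theorem}
\label{t3}
Every algebraic semisimple Frobenius manifold is given by (\ref{Frob}) for one of the
solutions (\ref{main}). Conversely, the manifold (\ref{Frob}) of a solution (\ref{main})
is algebraic provided that, for all $\alpha$ and $\beta$,
\begin{equation}
\label{nonres}
\mu_\alpha+\mu_\beta\ne-1,\qquad \mu_1+\mu_\alpha\ne-2,\qquad 2\mu_1\ne-3 .
\end{equation}
\end{theorem}
\pf
The $u_i$ are the eigenvalues of multiplication by $E$. So if $\mathcal F$ is algebraic,
the $u_i$ are algebraic functions of the $t^\alpha$, and conversely. The square
$\psi_{i1}^2$ is the value of the metric on $(\partial_i,\partial_i)$, and
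$\psi_{i\alpha}=\partial_it_\alpha/\psi_{i1}$. Hence all $\psi_\alpha$ are algebraic.
They are homogeneous of degree $\mu_\alpha$, so all $\mu_\alpha$ are rational, and
Theorem \ref{t2} applies.

For the converse, notice that a closed algebraic one-form $\omega$ that is homogeneous of
degree $e\ne0$ has the algebraic primitive $\omega(E)/e$. We apply this to $dt_\alpha$,
and then three times to (\ref{Frob}) to obtain $\mathcal F$. The degrees that occur are
$1+\mu_1+\mu_\alpha$, $1+\mu_\alpha+\mu_\beta$, $2+\mu_1+\mu_\alpha$ and $3+2\mu_1$.
\epf

If (\ref{nonres}) fails, the $\psi_\alpha$ are still algebraic, but the integrations may
introduce logarithms.

An element $c$ of a finite reflection group $W$ of rank $n$ is a {\it quasi-Coxeter
element} if it is a product of $n$ reflections that generate $W$. Baumeister, Gobet,
Roberts and Wegener \cite{BGRW} proved that the braid group acts transitively on the
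factorizations of such an element into $n$ reflections. We call two solutions
{\it equivalent} if they differ by analytic continuation, a renumbering of the $u_i$, and
conjugation by a diagonal matrix of signs.

\begin{theorem}
\label{t4}
Consider the irreducible semisimple algebraic Frobenius manifolds with degrees
$0<d_\alpha\le1$. The equivalence classes of their rotation coefficients are in bijection
with the pairs $(W,c)$, up to isometry, where $W$ is an irreducible finite real
reflection group and $c\in W$ is a quasi-Coxeter element.

Let $e^{2\pi\ii a_\alpha}$, with $0<a_1\le\dots\le a_n<1$, be the eigenvalues of $c$. The
manifolds that belong to $(W,c)$ are obtained from $\Gamma^0$ by choosing a nonzero
solution $\psi_1$ of (\ref{psi}) with eigenvalue $a_1-\frac12$. They have
\[
d_\alpha=1+a_1-a_\alpha,\qquad d=1-2a_1 .
\]
If $a_1<a_2$, the manifold is unique up to a rescaling of the metric.
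\end{theorem}
\pf
The condition $d_\alpha\le1$ says that $\mu_1$ is the smallest eigenvalue of $\V$. The
largest eigenvalue is then $-\mu_1$, and positivity of the degrees says that
$1+2\mu_1>0$. So all eigenvalues lie in $(-\frac12,\frac12)$.

By Theorems \ref{t3} and \ref{t1} these eigenvalues are the numbers
$\mu^0_\alpha+k_\alpha$. This forces $f=0$ and $k=0$. Hence $\Gamma=\Gamma^0$ and $n=r$,
so $c$ is a quasi-Coxeter element of $W$.

For spectrum in $(-\frac12,\frac12)$ the filtration $F$ is determined by $M$, by (iii).
So by Lemma \ref{l1} the solution is determined by $S$, and it is decomposable exactly
when $S$ is block diagonal. This happens exactly when $W$ is reducible.

Conversely, let $c=s_1\cdots s_n$ be a quasi-Coxeter element of an irreducible group $W$
of rank $n$. The roots form a basis of $\h$, so $f=0$ by Carter's lemma, and the tuple has
genus zero. By Proposition \ref{p3} the eigenvalues of $\V^0$ are the numbers
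$a_\alpha-\frac12$. They satisfy (\ref{nonres}). Theorem \ref{t3} therefore gives an
algebraic manifold with the stated degrees for every choice of $\psi_1$.

Finally, equivalence changes $S$ by braids and by signs of the roots, and these preserve
$(W,c)$. By \cite{BGRW}, any two tuples of $n$ roots with the same $(W,c)$ are related in
this way. Since $S$ determines the solution, the two solutions are equivalent.
\epf

This proves Dubrovin's conjecture, with the usual normalization that the unit has the
largest degree. The normalization is needed. Take three orthogonal roots, $k=(2,0,-2)$,
and an isotropic vector $\psi^0_1$ with nonzero components. The solution is
indecomposable, because the line $F^2$ lies in no coordinate plane. Theorem \ref{t3} with
$\mu_1=2$ gives an algebraic manifold with degrees $1,3,5$, although its group $A_1^3$ is
reducible.

\section{Examples}

\noindent
We first work out the simplest nonzero choice of the integers, $k=(1,0,\dots,0,-1)$. Write
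$\psi=\psi^0_1$ and $\nu=\mu^0_1$. Then $\psi^\top\psi=0$, and $\nu\ne-\frac12$ by
(\ref{k}). The first column of $A$ is $\psi+z\psi'+\cdots$, where
$(1+\nu-\V^0)\psi'=U\psi$. Multiplying by $\psi^\top$ gives
$(1+2\nu)\psi^\top\psi'=\psi^\top U\psi$. The matrix
$T=I-z^{-1}\psi\psi^\top/(\psi^\top\psi')$ satisfies (\ref{T}). Hence
\begin{equation}
\label{one}
\gamma_{ij}=\gamma^0_{ij}-(1+2\nu)\frac{\psi_i\psi_j}{\sum_lu_l\psi_l^2},
\end{equation}
where $\psi_i$ now denotes the $i$-th component of $\psi$. For $\Gamma^0=0$ this is the
example in \cite[\S7]{LM}.

Take $n=2p$ with $p\ge2$, and a rational number $0<\nu<\frac12$. Put
$w_j=u_{2j-1}-u_{2j}$. Let $\Gamma^0$ be the direct sum of the $p$ solutions
$\gamma^0_{2j-1,2j}=\ii\nu/w_j$, so that $W$ is a product of $p$ dihedral groups. For
nonzero constants $b_j$ take
\[
\psi_{2j-1}=b_jw_j^\nu,\qquad \psi_{2j}=\ii\,b_jw_j^\nu .
\]
Then (\ref{one}) is an indecomposable algebraic solution that is not rational. Its
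tau-function is
\[
\tau_I=\prod_{j=1}^pw_j^{-\nu^2/2}\,\Big(\sum_{j=1}^pb_j^2w_j^{1+2\nu}\Big)^{-1/2}.
\]

Next let $W$ be a symmetric group. By the Riemann--Hurwitz formula, $n-r-f$ is twice the
genus of the branched cover of $\mathbb P^1$ defined by the $n$ transpositions. The Stokes
matrix always has a finite braid orbit. If the genus is positive, however, Proposition
\ref{p2} shows that no solution with this Stokes matrix is algebraic. The smallest case is
$v_1=v_2=v_3$, which belongs to the Chazy solutions of Painlev\'e VI \cite{Ma1}.

Finally consider the quasi-Coxeter class $E_7(a_2)$ in Carter's notation \cite{Ca}. It is
not regular, so it is not covered by \cite{Di}. Its characteristic polynomial is
$(x^4-x^2+1)(x^3+1)$, so the numbers $12a_\alpha$ are $1,2,5,6,7,10,11$. Theorem \ref{t4}
gives an algebraic Frobenius manifold for this class, unique up to a rescaling of the
metric. It has charge $\frac56$ and degrees
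\[
1,\ \tfrac{11}{12},\ \tfrac23,\ \tfrac7{12},\ \tfrac12,\ \tfrac14,\ \tfrac16 .
\]

\end{document}
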